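\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\hb}{\overline h}
\newcommand{\cE}{\mathcal E}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Ch}{Ch}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\ini}{in}
\numberwithin{equation}{section}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmpl}[thm]{Example}
\newtheorem{ques}[thm]{Question}

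\title[Heights of semistable cycles]{Heights of semistable cycles.\\ Slopes, gauges and a reverse Minkowski theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the GIT height of a Chow semistable cycle over $\Qb$ is non-negative, as conjectured by Zhang, and we determine its least value in each dimension up to an additive error of $1$. For cycles of dimension $d$, it is at least the normalized height of $\P^d$ minus $1$, whatever the degree and the ambient space. In positive dimension it is also at least $1/4$, which is optimal. To prove these results, we attach to a Hermitian vector bundle a function on its points with values in Puiseux series, and we show that this function satisfies a Pythagorean inequality.

We also obtain a reverse Minkowski theorem over $\Qb$: in a Hermitian vector bundle without subspaces of covolume less than one, the points of multiplicative height at most $R$ lie in an algebraic set of dimension at most $12R^2$.
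\end{abstract}

\maketitle

\section*{Introduction}

The height of a projective variety depends on the lattice and on the metric chosen in the ambient vector space. It is natural to ask how small it can be made by varying these choices while keeping their covolume fixed.

Over a function field, the answer is given by the inequality of Cornalba and Harris \cite{CH88}: if the variety is semistable in the sense of geometric invariant theory, its normalized height is at least the slope of the bundle of linear forms. This relates a global invariant of a family to a geometric property of its generic member, and it is the source of many slope inequalities.

The purpose of this text is to establish the arithmetic counterpart of this inequality. Let $V$ be a Hermitian vector bundle of rank $m$ over the ring of integers of a number field $K$. Write $h(V)=-\widehat{\deg}(V)/[K:\Q]$ for its logarithmic covolume and $\sigma(V)=h(V)/m$. For an effective cycle $Z$ of dimension $d$ in the space of lines $\P(V)$, let $h_V(Z)$ be its height with respect to the Fubini--Study metric and set
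\[
\hb_V(Z)=\frac{h_V(Z)}{(d+1)\deg(Z)}.
\]
For the standard projective space $\P^d$, this normalized height is
\[
s_d=\sum_{j=2}^{d+1}\frac1{2j}=\frac12\log(d+1)+O(1).
\]
We put $c_0=0$ and $c_d=\max\{1/4,\ s_d-1\}$ for $d\ge1$.

\begin{thm*}
If $Z$ is Chow semistable, then $\hb_V(Z)\ge\sigma(V)+c_d$.
\end{thm*}

The \emph{GIT height} $\widehat h(Z)$ of a semistable cycle of $\P^{m-1}_{\Qb}$ is the infimum of $\hb_V(Z)-\sigma(V)$ over all structures of Hermitian vector bundle on $\Qb^m$. Thus $\widehat h(Z)\ge c_d$. On the other hand, the sum of the coordinate $d$-planes is semistable and has GIT height at most $s_d$. Hence, for every $m>d$, the infimum of the GIT heights of $d$-dimensional cycles lies in $[s_d-1,s_d]$, and it equals $s_d$ for $d=0,1$.

\medskip
We now describe the context of this result and its companions. Bost \cite{Bos94,Bos96} and Zhang \cite{Zha96} proved that the GIT height is bounded below by a negative constant independent of the field of definition, see also \cite{Sou95,Gas00}. Zhang conjectured that it is non-negative \cite[4.3]{Zha96}. Rabindranath and Sawin proved this for zero-cycles and for hyperplane arrangements \cite{RS15}. A general proof was proposed in the preprint \cite{Fer04}. It passes from small points of $Z$, which are lines of $V$, to lines of $V^\vee$ of the same height. We have not been able to justify this step, and the conjecture is treated as open in \cite{RS15}. Recently, Chen and Yuan removed the error term in the analogous inequality for linear subspaces of a tensor product, proving Bost's conjecture \cite{CY26}. We do not use their result.

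When $V$ is an orthogonal sum of lines, the Fubini--Study metric is toric and the theory of Burgos Gil, Philippon and Sombra \cite{BPS14} applies. For instance, $s_d$ is the mean value on the standard simplex of the corresponding roof function, which is half the entropy. For the trivial bundle, every cycle satisfies $\hb_V(Z)\ge s_d$ \cite[Theorem~5.2.3]{BGS94}. A general bundle can be compared with a split one through Siegel's lemma, but at a cost of order $\log m$. Our main result says that the toric lower bound holds for every bundle, at a cost of at most $1$. Namely, let $w_V(Z)$ be the normalized Chow weight of $Z$ for the Harder--Narasimhan filtration of $V$. Then, for every effective cycle, semistable or not (Theorem~\ref{thm:main}),
\[
\hb_V(Z)\ge w_V(Z)+c_d .
\]
We do not know whether $c_d$ can be replaced by $s_d$ when $d\ge2$.

This inequality has a consequence in the geometry of numbers. The reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RSD24} implies that a Euclidean lattice of rank $m\ge2$ without sublattices of covolume less than one has $\exp(O(R^2\log^2m))$ points of norm at most $R$. Over $\Qb$, the size of a set of points is measured by the dimension of its Zariski closure. If $h(W)\ge0$ for every subspace $W\subset V$, we prove that (Corollary~\ref{cor:mink})
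\[
\dim\overline{\{x\in V_{\Qb}\setminus\{0\}\mid h(x)\le\log R\}}\le 12R^2 .
\]
This bound does not depend on $m$ nor on $K$. For the trivial bundle, the dimension is $\min\{m,\lfloor R^2\rfloor\}$ when $R\ge1$. In terms of Zhang's successive minima, the $j$-th minimum of such a bundle is at least $\frac12\log j-O(1)$. We refer to \cite{Bal21} for the earlier comparisons between these minima and slopes.

\medskip
We next discuss the contents of each section and the origin of the methods. Section~\ref{sec:1} collects facts on slopes and heights. In Section~\ref{sec:2}, we degenerate cycles along flags. This reduces the problem to semistable bundles and already proves Zhang's conjecture. Lower bounds for heights in terms of Chow weights appear in \cite{Sou95,Zha96,EF02}, and the use of optimal destabilizing flags follows \cite{RR84,Che09}.

Sections~\ref{sec:3} and~\ref{sec:4} contain the main new ingredient. The heights of all polynomials on $V$ are encoded in a single function $\Phi$ on points with values in Puiseux series, in the spirit of \cite{BC11,BJ22}. We call it the gauge of $V$. The parallelogram law gives
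\[
\Phi(x+\tau y)^2\le\Phi(x)^2+\Phi(y)^2
\]
for a generic scalar $\tau$, and a Wronskian argument bounds the Jacobian of a point in terms of its gauge. We then choose a point whose Jacobian is almost maximal and perturb it, as in the lemmas of Auerbach and of Dvoretzky and Rogers. The outcome is a non-Archimedean norm lying below the gauge, with a gain that increases with the transcendence degree of the point.

In Section~\ref{sec:5}, we convert this gain into a bound for heights, using local heights as in \cite[Chapter~1]{BPS14} and an induction modeled on Zhang's theorem on successive minima. In Section~\ref{sec:6}, we obtain the constant $1/4$ from the arithmetic Bogomolov inequality, adapting Miyaoka's argument for the positivity of the second Chern class \cite{Miy87}. Section~\ref{sec:7} puts these results together.

\section*{Conventions and notations}

\begin{itemize}
\item We fix an embedding $\Qb\subset\C$, and $\gamma$ denotes Euler's constant.
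\item A \emph{bundle} is a Hermitian vector bundle over the ring of integers of a number field. We identify it with its base extensions and with its vector space over $\Qb$. Subspaces and quotients carry the induced structures, and direct sums are orthogonal.
\item Sums over the places $v$ of a number field $K$ are weighted by $n_v=[K_v:\Q_v]/[K:\Q]$, and arithmetic intersection numbers are divided by $[K:\Q]$.
\item Cycles are nonzero, effective, of pure dimension and defined over $\Qb$.
\end{itemize}

\section{Hermitian vector bundles and their associated heights}\label{sec:1}

In this section we recall the facts on slopes and on heights of cycles that we need.

\subsection{Slopes}
Let $V$ be a bundle. The height of a nonzero vector, $h(x)=\sum_vn_v\log\|x\|_v$, is that of the line it spans. The height of bundles is additive in exact sequences. We call $\sigma(V)$ the \emph{slope} of $V$; it is the opposite of the usual one. The bundle is \emph{semistable} if $\sigma(W)\ge\sigma(V)$ for all nonzero subspaces $W$. A direct sum of semistable bundles of the same slope is semistable.

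For a flag $0=V_0\subsetneq\dots\subsetneq V_s=V$, we write $V^i=V_i/V_{i-1}$, $m_i=\dim V^i$ and $\gr V=\bigoplus_iV^i$. The \emph{Harder--Narasimhan flag} is the unique flag such that the $V^i$ are semistable with strictly increasing slopes. It is defined over the field of definition of $V$. For this flag and $x\in V_i\setminus V_{i-1}$, we set $\lev(x)=\sigma(V^i)$. A basis is \emph{adapted} if it contains a basis of each $V_i$. The levels of the elements of an adapted basis add up to $h(V)$.

\begin{lem}\label{lem:basis}
A bundle $A$ of rank $r$ defined over $K$ has an adapted basis whose elements satisfy $h(u)\le\lev(u)+\log r+c_K$, with $c_K$ depending only on $K$.
\end{lem}

\begin{proof}
Every line of $A_i^\vee$ has height at least $-\sigma(A^i)$. Regard $A_i$ as a Euclidean lattice over $\Z$. Its dual is the twist of $A_i^\vee$ by the inverse different, so its nonzero vectors have length at least $e^{-\sigma(A^i)}$ times a positive constant depending on $K$. The product of the last minimum of a lattice and the first minimum of its dual is at most the rank \cite{Ban93}. Hence $A_i$ is spanned by vectors of height at most $\sigma(A^i)+\log r+c_K$, and we choose the basis among these vectors.
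\end{proof}

\begin{lem}\label{lem:tensor}
Let $(u_p)$ and $(u'_q)$ be adapted bases of two bundles $A$ and $B$, and let $g=\sum g_{pq}\,u_p\otimes u'_q$. If $g_{pq}\ne0$, then $\lev(u_p)+\lev(u'_q)\le h(g)$.
\end{lem}

\begin{proof}
Among the pairs of levels occurring in $g$, choose one, $(\sigma(A^i),\sigma(B^j))$, with maximal sum. The image $\bar g$ of $g$ in $A/A_{i-1}\otimes B/B_{j-1}$ is a nonzero element of $A^i\otimes B^j$ and $h(\bar g)\le h(g)$. It defines an isomorphism $U^\vee\to U'$ for some subspaces $U\subset A^i$ and $U'\subset B^j$ of dimension $\rho\ge1$, with operator norm at most $\|\bar g\|_v$ at each place. Taking determinants, $h(U)+h(U')\le\rho\,h(\bar g)$. By semistability, the left-hand side is at least $\rho(\sigma(A^i)+\sigma(B^j))$.
\end{proof}

\subsection{Heights of cycles}
Let $Z$ be a cycle of $\P(V)$ of dimension $d$. Throughout the text we write
\[
a=d+1,\qquad D=\deg(Z).
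\]
The height $h_V(Z)$ is the arithmetic self-intersection of $\overline{\cO(1)}$ on the closure of $Z$. When $Z$ is irreducible, Zhang's theorem \cite[Theorem~5.2]{Zha95} gives
\begin{equation}\label{eq:zhang}
\inf_{x\in Z(\Qb)}h(x)\le\hb_V(Z)\le\mu^{\rm ess}(Z),
\end{equation}
where $\mu^{\rm ess}$ is the essential minimum. In general, $\hb_V(Z)$ is a weighted average of the normalized heights of the components.

The Chow form $\Ch_Z\in(\Sym^DV)^{\otimes a}$ is a polynomial function on $(V^\vee)^a$. Let $\|\Ch_Z\|_v$ be its Gauss norm if $v$ is finite, and the exponential of the mean of $\log|\Ch_Z|_v$ over the product of the unit spheres if $v$ is Archimedean. Then \cite[\S4.3]{BGS94}
\begin{equation}\label{eq:chow}
\hb_V(Z)=\frac1{aD}\sum_vn_v\log\|\Ch_Z\|_v+\sum_{j=1}^{m-1}\frac1{2j}.
\end{equation}
The cycle is \emph{Chow semistable} if some nonconstant homogeneous $\SL(V)$-invariant polynomial does not vanish at $\Ch_Z$.

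\begin{exmpl}\label{exm:coord}
We have $\hb_V(\P(V))=\sigma(V)+s_{m-1}$, see \cite[Example~6.2.6]{BPS14} for the trivial bundle. For this bundle, the sum $Z$ of all coordinate $d$-planes satisfies $\hb_V(Z)=s_d$. Its stabilizer contains the monomial matrices, which act irreducibly on $V$. Hence $Z$ is Chow semistable \cite{Kem78}.
\end{exmpl}

\section{Degeneration of cycles}\label{sec:2}

We now study how the height changes when a bundle is replaced by a graded one.

\begin{defn}
Consider a flag of $V$ and real numbers $r_1<\dots<r_s$. A splitting of the flag decomposes $\Ch_Z$ into components of multidegree $(e_1,\dots,e_s)$ with respect to $V^1,\dots,V^s$, with $\sum e_i=aD$. The \emph{weight} $w_r(Z)$ is the maximum of $\frac1{aD}\sum e_ir_i$ over the nonzero components. The sum of the components attaining it is the \emph{initial form} $\ini_r(\Ch_Z)\in(\Sym^D\gr V)^{\otimes a}$. Neither depends on the splitting. For the Harder--Narasimhan flag and $r_i=\sigma(V^i)$, we denote the weight by $w_V(Z)$.
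\end{defn}

\begin{prop}\label{prop:degen}
The initial form is the Chow form of a cycle $Z_0$ of $\P(\gr V)$, and $\hb_V(Z)\ge\hb_{\gr V}(Z_0)$.
\end{prop}

\begin{proof}
The vectors $r$ giving a fixed initial form constitute a relatively open rational polyhedral cone, so we may assume that the $r_i$ are integers. Given a splitting, let $z\in\mathbb G_m$ act on $V^i$ by $z^{r_i}$. Then $z^{-aDw_r(Z)}(z\cdot\Ch_Z)$ is a polynomial in $z^{-1}$ with constant term $\ini_r(\Ch_Z)$. The first statement follows because the Chow variety is closed.

At each place $v$, we can choose a splitting inducing an isometry between $V$ and $\gr V$. If $v$ is finite, it is then clear that $\|\ini_r(\Ch_Z)\|_v\le\|\Ch_Z\|_v$. If $v$ is Archimedean, the unit circle acts by isometries, and the same inequality follows from Jensen's inequality in the variable $z^{-1}$. We conclude by \eqref{eq:chow}.
\end{proof}

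\begin{cor}\label{cor:HN}
Let $Z$ be a cycle of $\P(V)$.
\begin{enumerate}
\item There are a semistable bundle $V'$ of slope zero and a cycle $Z'$ of $\P(V')$ of dimension $d$ such that
$\hb_V(Z)\ge w_V(Z)+\hb_{V'}(Z')$.
\item $\hb_V(Z)\ge w_V(Z)$.
\item If $Z$ is Chow semistable, then $w_V(Z)\ge\sigma(V)$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:degen} to the Harder--Narasimhan flag. Let $V'$ be obtained from $\gr V$ by multiplying the Archimedean norms of $V^i$ by $e^{-\sigma(V^i)}$. It is semistable of slope zero. All the components of $\Ch_{Z_0}$ have the same weight, so \eqref{eq:chow} gives $\hb_{\gr V}(Z_0)=\hb_{V'}(Z_0)+w_V(Z)$. This proves (1). The points of $\P(V')$ have non-negative height, and (2) follows from \eqref{eq:zhang}.

For (3), take an invariant which does not vanish at $\Ch_Z$. One of its monomials does not vanish there either. By invariance under the diagonal torus of $\SL(V)$, the total multidegree of this monomial is proportional to $(m_1,\dots,m_s)$. Hence $w_V(Z)\ge\frac1m\sum m_i\sigma(V^i)=\sigma(V)$.
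\end{proof}

We will also degenerate along a second flag. The following is the theorem on the optimal destabilizing one-parameter subgroup, applied to the vector $\Ch_Z$ and the group $\GL(V)$, together with the semistability of the limit under the Levi subgroup, see \cite{Kem78} and \cite[Proposition~1.12]{RR84}.

\begin{thm}\label{thm:kempf}
There are a flag of $V$, rational numbers $\theta_1>\dots>\theta_s$, and a homogeneous polynomial $I$ of degree $n\ge1$ on $(\Sym^D\gr V)^{\otimes a}$, defined over $\Qb$, such that $I(\ini_{-\theta}(\Ch_Z))\ne0$ and
\[
I(g\cdot P)=\prod_i\det(g_i)^{naD\theta_i}\,I(P)\qquad\text{for all }P\text{ and all }g=(g_i)\in\prod_i\GL(V^i).
\]
\end{thm}

Since $I(g\cdot P)$ is a homogeneous polynomial of degree $naD$ in $g$, we have $\theta_i\ge0$ and $\sum m_i\theta_i=1$.

\section{The gauge of a Hermitian vector bundle}\label{sec:3}

Let $\Omega=\bigcup_n\C((t^{1/n}))$ be the field of Puiseux series, with the absolute value which is trivial on $\C$ and such that $|t|=e^{-1}$. We put $F_n=\Qb((t^{1/n}))$, $F=\bigcup_nF_n$ and $V_\Omega=V\otimes_{\Qb}\Omega$. Automorphisms and derivations of $\C$ over $\Qb$ act on $\Omega$ and on $V_\Omega$ coefficient by coefficient. The former preserve the absolute value and the latter do not increase it. The coefficients of finitely many series generate a countable subfield of $\C$.

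Let $S_k=\Sym^kV^\vee$. For a nonzero $f\in S_k$, let $\|f\|_v$ be its Gauss norm if $v$ is finite and its supremum on the unit sphere if $v$ is Archimedean. We set $h(f)=\sum n_v\log\|f\|_v$ and $H(f)=e^{h(f)}$. Note that $H(f^n)=H(f)^n$.

\begin{defn}
The \emph{gauge} of $V$ is the function defined, for $x\in V_\Omega$, by
\[
\Phi(x)=\sup\Big\{\Big(\frac{|f(x)|}{H(f)}\Big)^{1/k}\ \Big|\ k\ge1,\ f\in S_k\setminus\{0\}\Big\}.
\]
\end{defn}

Comparing $V$ with the trivial bundle and applying the product formula to a coefficient of $f$, we get $H(f)\ge c^k$ for some $c>0$. Thus $0<\Phi(x)<\infty$ for $x\ne0$. Moreover $\Phi(zx)=|z|\Phi(x)$ for $z\in\Omega$, and $\Phi$ is invariant under the automorphisms of $\C$ over $\Qb$.

We also regard $S_k$ as a bundle, using the $L^2$-norms for the invariant probability measure on the unit sphere. They are smaller than the supremum norms, by a factor of at most $(\dim S_k)^{1/2}$. By Lemma~\ref{lem:basis}, $S_k$ has an adapted basis $B_k$ such that
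\begin{equation}\label{eq:Bk}
|u(x)|\le(k+2)^{C}e^{\lev(u)}\Phi(x)^k\qquad\text{for }u\in B_k,\ x\in V_\Omega\setminus\{0\},
\end{equation}
with $C$ depending only on $V$.

\begin{prop}\label{prop:pyth}
Let $x,y\in V_\Omega$ and let $\tau\in\C$ be transcendental over the field generated by their coefficients. Then
\[
\Phi(x+\tau y)^2\le\Phi(x)^2+\Phi(y)^2 .
\]
\end{prop}

\begin{proof}
We may assume that $p=\Phi(x)$ and $q=\Phi(y)$ are positive. Let $f\in S_k$ be nonzero and write
\[
f(X+Y)f(X-Y)=\sum_{i+j=2k}g_{ij}(X,Y),\qquad g_{ij}\in S_i\otimes S_j .
\]
At a finite place, $\|g_{ij}\|_v\le\|f\|_v^2$. At an Archimedean place, the parallelogram law gives $\|X+Y\|_v\|X-Y\|_v\le\|X\|_v^2+\|Y\|_v^2$. By Cauchy's estimate on the product of the spheres of radii $p$ and $q$, the supremum of $g_{ij}$ on the product of the unit spheres is at most $\|f\|_v^2(p^2+q^2)^kp^{-i}q^{-j}$. Therefore, if $g_{ij}\ne0$, its height in the bundle $S_i\otimes S_j$ satisfies
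\[
e^{h(g_{ij})}\le H(f)^2(p^2+q^2)^kp^{-i}q^{-j}.
\]
Expand $g_{ij}$ in the basis $B_i\otimes B_j$. Lemma~\ref{lem:tensor}, the bound \eqref{eq:Bk} and the ultrametric inequality give
\[
|g_{ij}(x,\tau y)|\le(2k+2)^{2C}e^{h(g_{ij})}p^iq^j\le(2k+2)^{2C}H(f)^2(p^2+q^2)^k .
\]
Since $\tau$ is transcendental, $|f(x+\tau y)|=|f(x-\tau y)|$. Hence $|f(x+\tau y)|^2$ satisfies the same bound. We apply this to the powers of $f$ to remove the factor $(2k+2)^{2C}$, and the statement follows.
\end{proof}

\begin{prop}\label{prop:sum}
Let $V=\bigoplus_iV^i$ and $y=(y_i)\in V_\Omega$. Then $\Phi(y)^2\ge\sum_i\Phi_i(y_i)^2$, where $\Phi_i$ is the gauge of $V^i$.
\end{prop}

\begin{proof}
We discard the indices with $y_i=0$. Let $f_i$ be a form of degree $k_i$ on $V^i$, and put $k=\sum k_i$ and $\alpha_i=k_i/k$. Then $H(\prod f_i)=\prod H(f_i)\alpha_i^{k_i/2}$. Replacing the $f_i$ by powers, we can prescribe the positive rational numbers $\alpha_i$, subject to $\sum\alpha_i=1$. Hence $\Phi(y)\ge\prod_i(\Phi_i(y_i)\alpha_i^{-1/2})^{\alpha_i}$. We let $\alpha_i$ tend to $\Phi_i(y_i)^2/\sum_j\Phi_j(y_j)^2$.
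\end{proof}

\begin{defn}
The \emph{volume} of $x\in V_\Omega$ is
\[
\vol(x)=\max|\det(\partial_1x,\dots,\partial_mx)|,
\]
where $\partial_1,\dots,\partial_m$ run over the derivations of $\C$ over $\Qb$, and the determinant is computed in any basis of $V$ over $\Qb$.
\end{defn}

The maximum exists, because these determinants are bounded and lie in a single field $\C((t^{1/n}))$. A point of $V\otimes\C$ with algebraically independent coordinates has volume $1$.

\begin{prop}\label{prop:wronsk}
For every $x\in V_\Omega$, we have $\Phi(x)\ge e^{\sigma(V)+s_{m-1}}\vol(x)^{1/m}$.
\end{prop}

\begin{proof}
Assume that $\vol(x)>0$ and let $J=(\partial_1x,\dots,\partial_mx)$ realize it. Put $B=B_0\cup\dots\cup B_k$ and consider the Wronskian
\[
\mathcal W=\det\big(\partial_1^{\alpha_1}\cdots\partial_m^{\alpha_m}(u(x))\big)_{|\alpha|\le k,\ u\in B}.
\]
By the chain rule, this matrix is the product of two matrices. The first one is block triangular with respect to the order of derivation, with diagonal blocks $\Sym^jJ$ for $0\le j\le k$. The second one consists of the partial derivatives of order at most $k$ of the polynomials $u$, evaluated at $x$. Its determinant lies in $\Qb^\times$, as one sees in the basis of monomials. Hence
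\[
|\mathcal W|=\vol(x)^{M/m},\qquad M=\sum_{j\le k}j\dim S_j .
\]
On the other hand, $|\mathcal W|\le\prod_{u\in B}|u(x)|$. By \eqref{eq:Bk},
\[
\frac Mm\log\vol(x)\le M\log\Phi(x)+\sum_{j\le k}h(S_j)+O(k^m\log k).
\]
The arithmetic Hilbert--Samuel formula for $\P(V)$ and Example~\ref{exm:coord} give $h(S_j)=-j\dim S_j\,(\sigma(V)+s_{m-1}+o(1))$. Since $M$ has order $k^{m+1}$, we conclude by dividing by $M$ and letting $k\to\infty$.
\end{proof}

\section{Admissible frames}\label{sec:4}

In this section we bound the gauge from below by a norm.

\begin{defn}
A \emph{frame} of $V$ is a basis $\ell=(\ell_1,\dots,\ell_m)$ of $V^\vee\otimes F$. For a nonzero $y\in V_\Omega$, we put $\|y\|_\ell=\max_i|\ell_i(y)|$. The point $(\ell_1(y):\dots:\ell_m(y))$ reduces to a point of $\P^{m-1}(\C)$, and we define $\delta_\ell(y)$ as one plus the transcendence degree of this point over $\Qb$. The frame is \emph{admissible} if, for all $y\ne0$,
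\[
\Phi(y)\ge\delta_\ell(y)^{1/2}\,\|y\|_\ell .
\]
\end{defn}

\begin{lem}\label{lem:union}
If $V=\bigoplus_iV^i$ and $\ell^i$ is an admissible frame of $V^i$ for each $i$, then the union $\ell$ of the $\ell^i$ is an admissible frame of $V$.
\end{lem}

\begin{proof}
We have $\delta_\ell(y)\le\sum\delta_{\ell^i}(y_i)$, where the sum is over the indices such that $\|y_i\|_{\ell^i}=\|y\|_\ell$. The statement follows from Proposition~\ref{prop:sum}.
\end{proof}

\begin{thm}\label{thm:frame}
Every bundle $V$ has an admissible frame $\ell$ such that
\[
\frac1m\log|\det\ell|\ge\sigma(V)-1+\frac\gamma2 .
\]
\end{thm}

\begin{proof}
By Proposition~\ref{prop:wronsk}, the supremum $\kappa$ of $\vol(x)/\Phi(x)^m$ over $x\ne0$ is finite, and it is positive. Fix $\varepsilon>0$ and choose $x\ne0$ with $\vol(x)\ge e^{-\varepsilon}\kappa\,\Phi(x)^m$. Let $\partial_1,\dots,\partial_m$ realize $\vol(x)$. Let $k_1\subset\C$ be the field generated over $\Qb$ by the coefficients of $x$ and of the $\partial_ix$, and let $\lambda=(\lambda_1,\dots,\lambda_m)$ be the basis of $V^\vee\otimes\Omega$ dual to $(\partial_ix)_i$. Then $|\det\lambda|=\vol(x)^{-1}$. Put
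\[
\rho=\frac{\Phi(x)}{\sqrt{em}}.
\]

We first prove an inequality for $\lambda$. Let $y\in V_\Omega$ be nonzero, $1\le\delta\le m$, and let $\partial'_1,\dots,\partial'_\delta$ be derivations. Let $k_2$ be the field generated over $\Qb$ by the coefficients of $y$ and of the $\partial'_jy$, and assume that $k_1$ and $k_2$ are algebraically independent over $\Qb$. They are then linearly disjoint. For a set $T\subset\{1,\dots,m\}$ with $\delta$ elements, write $\Delta_T(\lambda)=\det(\lambda_i(\partial'_jy))_{i\in T,\,j\le\delta}$. We claim that
\begin{equation}\label{eq:minor}
|\Delta_T(\lambda)|\le e^{\varepsilon}\Big(\frac{\Phi(y)}{\rho\sqrt\delta}\Big)^{\delta}.
\end{equation}

Let $\tau\in\C$ be transcendental over $k_1k_2$ and let $z$ be a rational power of $t$. For $i\notin T$, there is a derivation of $\C$ which agrees with $\partial_i$ on $k_1$ and vanishes on $k_2(\tau)$. For $j\le\delta$, there is one which agrees with $\partial'_j$ on $k_2$ and vanishes on $k_1(\tau)$. These $m$ derivations send $x+\tau zy$ to the vectors $\partial_ix$ and $\tau z\,\partial'_jy$, respectively. Using Proposition~\ref{prop:pyth}, we obtain
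\[
\vol(x)\,|z|^\delta|\Delta_T(\lambda)|\le\vol(x+\tau zy)\le\kappa\big(\Phi(x)^2+|z|^2\Phi(y)^2\big)^{m/2}.
\]
By the choice of $x$,
\[
|z|^\delta|\Delta_T(\lambda)|\le e^\varepsilon\Big(1+\frac{|z|^2\Phi(y)^2}{\Phi(x)^2}\Big)^{m/2}\le\exp\Big(\varepsilon+\frac{m|z|^2\Phi(y)^2}{2\Phi(x)^2}\Big).
\]
Letting $|z|^2$ tend to $\delta\,\Phi(x)^2/(m\,\Phi(y)^2)$, we get \eqref{eq:minor}.

Next we specialize $\lambda$ to a frame. Truncating the series defining $\lambda$ at a high order multiplies this basis by a matrix congruent to the identity. This changes neither $|\det\lambda|$ nor $\max_T|\Delta_T(\lambda)|$. After this truncation, the coefficients of $\lambda$ lie in a finitely generated $\Qb$-algebra $A\subset k_1$, in which we may assume that the leading coefficient of $\det\lambda$ is invertible. Choose a homomorphism of $\Qb$-algebras $A\to\Qb$ and let $\ell$ be the image of $\lambda$. It is a frame and $|\det\ell|=\vol(x)^{-1}$. For $k_2$ as above, the homomorphism extends to $A\otimes_{\Qb}k_2\to k_2$, and $A\otimes_{\Qb}k_2$ is a subring of $\C$. Applying this map to the coefficients of a series does not increase its absolute value. Hence \eqref{eq:minor} holds with $\ell$ in place of $\lambda$. Both sides of this new inequality are unchanged when $y$ and the $\partial'_j$ are conjugated by an automorphism of $\C$ over $\Qb$. Since $k_1$ and $k_2$ are countable, such an automorphism can make them independent. Thus the inequality for $\ell$ holds for all $y$ and all derivations.

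Now let $y\ne0$ and $\delta=\delta_\ell(y)$. Write $\ell_i(y)=t^b(\xi_i+\cdots)$, with $|t^b|=\|y\|_\ell$ and $\xi_i\in\C$. After multiplying $y$ by a complex number transcendental over its coefficients, the $\xi_i$ generate a field of transcendence degree $\delta$. Choose a transcendence basis $(\xi_i)_{i\in T}$ of this field and derivations $\partial'_j$ dual to it. Derivations vanish on $F$, so $\ell_i(\partial'_jy)=\partial'_j(\ell_i(y))$ and $|\Delta_T(\ell)|=\|y\|_\ell^\delta$. Therefore
\[
\Phi(y)\ge e^{-\varepsilon}\rho\;\delta_\ell(y)^{1/2}\|y\|_\ell .
\]
Finally, by Proposition~\ref{prop:wronsk},
\[
\log\rho+\frac1m\log|\det\ell|\ge\sigma(V)+s_{m-1}-\frac12\log(em)=\sigma(V)-1+\frac12\Big(\sum_{j=1}^m\frac1j-\log m\Big).
\]
The expression in parentheses is strictly larger than $\gamma$. We take $\varepsilon$ small enough and multiply $\ell$ by a power of $t$ whose absolute value lies in $[e^{-2\varepsilon}\rho,e^{-\varepsilon}\rho]$. The resulting frame has the stated properties.
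\end{proof}

\section{Local and global heights}\label{sec:5}

We now pass from admissible frames to heights of cycles, by comparing local heights over the discretely valued fields $F_n$.

\subsection{Local heights}
Consider functions on $V_\Omega$ of the form $N(y)=\max_i|g_i(y)|^{1/k}$, for a finite family of forms $g_i\in S_k\otimes F_n$ without common zeros in $\P(V)$. Such a function defines a metric with a semipositive model on $\cO(1)$ over $\P(V)_{F_n}$, by $\|s(y)\|=|s(y)|/N(y)$. The norm attached to a frame is an example. We denote by $N_{\rm triv}$ the norm attached to any basis of $V^\vee$ over $\Qb$.

Given a cycle $Z$ and such functions $N_1,\dots,N_a$, take the local height of $Z$ with respect to these metrics, subtract the one with respect to $N_{\rm triv},\dots,N_{\rm triv}$, and divide by $aD$. The result, denoted $\cE_Z(N_1,\dots,N_a)$, does not depend on the choice of sections nor on $n$. By \cite[Theorem~1.4.17]{BPS14}, it is symmetric, it is compatible with direct images of cycles, and
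\begin{equation}\label{eq:change}
\cE_Z(N_1,\dots,N_d,N)-\cE_Z(N_1,\dots,N_d,N')=\frac1a\int\log\frac N{N'}\,d\mu ,
\end{equation}
where $\mu=D^{-1}c_1(N_1)\wedge\dots\wedge c_1(N_d)\wedge\delta_Z$ is a probability measure on the Berkovich space of $\P(V)_{F_n}$. In particular, $\cE_Z$ is non-decreasing in each variable. We write $\cE_Z(N)=\cE_Z(N,\dots,N)$.

Fix a basis of $V$ over $\Qb$. For a frame $\ell$, let $g_\ell\in\GL(V\otimes F)$ be the map sending $y$ to the vector with coordinates $\ell_i(y)$. The local form of \eqref{eq:chow}, see \cite[\S4.3]{BGS94} or \cite[\S1]{Zha96}, reads
\begin{equation}\label{eq:localchow}
\cE_Z(\|\cdot\|_\ell)=\frac1{aD}\log|g_\ell\cdot\Ch_Z|,
\end{equation}
where $|P|$ denotes the maximum of the absolute values of the coefficients of $P$.

\begin{defn}
We denote by $\cN$ the set of functions
\[
N(y)=\max_i\big(e^{-\beta_i}|f_i(y)|\big)^{1/k},
\]
where $f_1,\dots,f_p$ are nonzero forms in some $S_k$ without common zeros in $\P(V)$, and $\beta_i\ge h(f_i)$ are rational numbers.
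\end{defn}

Replacing $(f_i,\beta_i)$ by $(f_i^n,n\beta_i)$ for all $i$ does not change $N$. Hence $\cN$ is closed under finite maxima. Its pointwise supremum is $\Phi$.

\begin{lem}\label{lem:N}
For every $N\in\cN$ and every cycle $Z$, we have $\cE_Z(N)\le\hb_V(Z)$.
\end{lem}

\begin{proof}
Let $U$ be the direct sum of $p$ lines, where the $i$-th basis vector has norm $\|f_i\|_v^{-1}$ at the finite places and $e^{h(f_i)-\beta_i}\|f_i\|_v^{-1}$ at the Archimedean ones. These lines have heights $-\beta_i$, and the standard basis is adapted. Let $\pi=(f_1,\dots,f_p)\colon\P(V)\to\P(U)$. The function $N^k$ is the inverse image of the norm attached to the frame $(t^{\beta_i}z_i)_i$ of $U$, where the $z_i$ are the coordinates, and $N_{\rm triv}^k$ is the inverse image of the trivial norm. By \eqref{eq:localchow} and Corollary~\ref{cor:HN}(2),
\[
k\,\cE_Z(N)=w_U(\pi_*Z)\le\hb_U(\pi_*Z).
\]
We have $\|\pi(x)\|_v\le\|x\|_v^k$ at the finite places and $\|\pi(x)\|_v\le\sqrt p\,\|x\|_v^k$ at the Archimedean ones. The analogue of \eqref{eq:change} at each place gives $\hb_U(\pi_*Z)\le k\,\hb_V(Z)+\frac12\log p$. Passing to powers of the $f_i$, we let $k\to\infty$ while keeping $N$ and $p$ fixed.
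\end{proof}

\begin{prop}\label{prop:compare}
Let $\ell$ be an admissible frame of $V$. For every cycle $Z$,
\[
\hb_V(Z)\ge\cE_Z(\|\cdot\|_\ell)+\frac{\log a!}{2a}.
\]
\end{prop}

\begin{proof}
We may assume that $Z$ is irreducible. Fix $\varepsilon>0$ and write $N_\ell=\|\cdot\|_\ell$. We construct $N_1,\dots,N_a\in\cN$ inductively. Suppose that $N_1,\dots,N_{j-1}$ have been chosen and consider, over a suitable $F_n$, the measure
\[
\mu_j=D^{-1}c_1(N_1)\wedge\dots\wedge c_1(N_{j-1})\wedge c_1(N_\ell)^{\wedge(a-j)}\wedge\delta_Z .
\]
Take a normal model of $Z$ on which all these metrics are defined and which maps to $\P^{m-1}$ through $\ell$. The measure $\mu_j$ is supported on the points $\xi$ attached to the components of the special fibre on which the corresponding intersection number is nonzero \cite[Definition~1.3.15]{BPS14}. The image in $\P^{m-1}_{\Qb}$ of such a component has dimension at least $a-j$.

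The completed residue field of $\xi$ is a discretely valued extension of $F_n$, whose residue field is finitely generated over $\Qb$. By Cohen's structure theorem, it embeds isometrically over $F_n$ into $\Omega$. Thus $\xi$ is represented by a vector $y\in V_\Omega$ with $\delta_\ell(y)\ge a-j+1$. There are finitely many such points, so we can choose $N_j\in\cN$ such that, for each of them,
\[
N_j(y)\ge e^{-\varepsilon}\Phi(y)\ge e^{-\varepsilon}(a-j+1)^{1/2}N_\ell(y).
\]
By \eqref{eq:change},
\[
\cE_Z(N_1,\dots,N_a)-\cE_Z(N_\ell)=\frac1a\sum_{j=1}^a\int\log\frac{N_j}{N_\ell}\,d\mu_j\ge\frac{\log a!}{2a}-\varepsilon .
\]
Finally, $\cE_Z(N_1,\dots,N_a)\le\cE_Z(\max_jN_j)\le\hb_V(Z)$ by Lemma~\ref{lem:N}.
\end{proof}

\subsection{Global heights}

\begin{thm}\label{thm:growth}
Let $V$ be a semistable bundle of slope zero and $Z$ a cycle of $\P(V)$ of dimension $d=a-1$. Then
\[
\hb_V(Z)\ge\frac{\log a!}{2a}-1+\frac\gamma2\ge s_d-1 .
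\]
\end{thm}

\begin{proof}
Consider the flag, the numbers $\theta_i$ and the polynomial $I$ of Theorem~\ref{thm:kempf}, and let $Z_0$ be the cycle of $\P(\gr V)$ with Chow form $\ini_{-\theta}(\Ch_Z)$. For each $i$, choose a frame $\ell^i$ of $V^i$ as in Theorem~\ref{thm:frame}. By Lemma~\ref{lem:union}, their union $\ell$ is an admissible frame of $\gr V$. We define $g_\ell$ using a basis compatible with the decomposition of $\gr V$. The coefficients of $I$ and the nonzero number $I(\Ch_{Z_0})$ are algebraic, so
\[
|g_\ell\cdot\Ch_{Z_0}|^n\ge|I(g_\ell\cdot\Ch_{Z_0})|=\prod_i|\det\ell^i|^{naD\theta_i}.
\]
Recall that $\theta_i\ge0$ and $\sum m_i\theta_i=1$. By \eqref{eq:localchow},
\[
\cE_{Z_0}(\|\cdot\|_\ell)\ge\sum_i\theta_i\log|\det\ell^i|\ge\sum_i\theta_i\,h(V^i)-1+\frac\gamma2 .
\]
Setting $\theta_{s+1}=0$, we have $\sum_i\theta_ih(V^i)=\sum_i(\theta_i-\theta_{i+1})h(V_i)$, which is non-negative by the semistability of $V$. The first inequality now follows from Propositions~\ref{prop:degen} and~\ref{prop:compare}. The second one follows from the estimates $\log a!\ge a\log a-a+1$ and $2s_d+1\le\log a+\gamma+\frac1{2a}$.
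\end{proof}

\section{Height of curves}\label{sec:6}

In small dimension, the previous bound is weaker than the following one, which is optimal for curves.

\begin{thm}\label{thm:curves}
Let $V$ be a semistable bundle of slope zero and $Z$ a cycle of $\P(V)$ of dimension $d\ge1$. Then $\hb_V(Z)\ge1/4$.
\end{thm}

We will use three results on a regular arithmetic surface with geometrically connected generic fibre. For a Hermitian vector bundle $G$ on it, let $\ch_2(G)$ be the degree of its second arithmetic Chern character.
\begin{enumerate}
\item If $G$ has rank $r$ and is semistable on the geometric generic fibre, then $2\ch_2(G)\le\widehat c_1(G)^2/r$. This is the arithmetic Bogomolov inequality \cite{Mor94}.
\item For a subbundle $G'\subset G$ and the induced metrics, the number $\ch_2(G')+\ch_2(G/G')-\ch_2(G)$ is a positive multiple of the squared $L^2$-norm of the second fundamental form. When the metric of $G$ is flat, it equals $-\deg(G')/2$, see \cite{GS90,Mor94}.
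\item A Hermitian $\Q$-line bundle $M$ of degree zero on the generic fibre satisfies $M^2\le0$. This is the Hodge index theorem of Faltings and Hriljac.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
We may assume that $Z$ is irreducible. Suppose first that $d=1$. Take a regular model of the normalization of $Z$ which maps to $\P(V)$, and let $L$ be the inverse image of $\overline{\cO(1)}$. Then $L$ is nef and $L^2=h_V(Z)$. Let $Q$ be the quotient of the constant bundle $V$ by $L^{-1}$. After passing to a higher regular model, the Harder--Narasimhan filtration of $Q$ on the generic fibre extends to a filtration by subbundles $0=Q_0\subset\dots\subset Q_s=Q$. Let $G_i=Q_i/Q_{i-1}$, with the induced metric, let $r_i$ be its rank, and put
\[
M_i=\widehat c_1(G_i),\qquad u_i=\frac{\deg(G_i)}{r_iD}.
\]
Then $u_1>\dots>u_s$. Since $\ch_2(V)=0$, the statements (2) and (1) give
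\[
D=L^2+2\ch_2(Q)\le L^2+2\sum_i\ch_2(G_i)\le L^2+\sum_i\frac{M_i^2}{r_i}.
\]
Applying (3) to $M_i-r_iu_iL$ and using that $L^2\ge0$,
\[
\sum_i\frac{M_i^2}{r_i}\le2\sum_iu_i\,M_i\cdot L-u_1^2L^2 .
\]
The Hermitian line bundle $\det(Q/Q_i)$ is nef. Indeed, it is the determinant of a quotient of a constant bundle, and its degree at an algebraic point is $-h(V/W)=h(W)\ge0$ for some subspace $W$. Hence $\widehat c_1(Q/Q_i)\cdot L\ge0$. Moreover $\widehat c_1(Q)\cdot L=L^2$, because $h(V)=0$. Therefore
\[
\sum_iu_i\,M_i\cdot L=u_1L^2-\sum_{i=1}^{s-1}(u_i-u_{i+1})\,\widehat c_1(Q/Q_i)\cdot L\le u_1L^2 .
\]
Combining these inequalities, $D\le(1+2u_1-u_1^2)L^2\le2L^2$. Thus $\hb_V(Z)=L^2/(2D)\ge1/4$.

Now let $d\ge2$ and $\varepsilon>0$. By the arithmetic Hilbert--Samuel formula \cite[Theorem~1.4]{Zha95} and Minkowski's theorem, for large $k$ there is a nonzero section $s$ of $\cO(k)$ on $Z$ with $\sum_vn_v\log\sup\|s\|_v\le-k(\hb_V(Z)-\varepsilon)$. The inductive formula for heights gives
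\[
h_V(\operatorname{div}(s))\le k\,h_V(Z)-kD(\hb_V(Z)-\varepsilon)=kD(d\,\hb_V(Z)+\varepsilon).
\]
Hence $\hb_V(\operatorname{div}(s))\le\hb_V(Z)+\varepsilon$, and we conclude by induction on $d$.
\end{proof}

\section{GIT heights and successive minima}\label{sec:7}

We can now prove the results stated in the introduction.

\begin{thm}\label{thm:main}
Let $V$ be a bundle and $Z$ a cycle of $\P(V)$ of dimension $d$. Then
\[
\hb_V(Z)\ge w_V(Z)+c_d .
\]
If $Z$ is Chow semistable, then $\hb_V(Z)\ge\sigma(V)+c_d$, and so $\widehat h(Z)\ge c_d$.
\end{thm}

\begin{proof}
For $d=0$, the first statement is Corollary~\ref{cor:HN}(2). For $d\ge1$, it follows from Corollary~\ref{cor:HN}(1) and Theorems~\ref{thm:growth} and~\ref{thm:curves}. The second statement follows from the first one and Corollary~\ref{cor:HN}(3).
\end{proof}

For $1\le j\le m$, Zhang's $j$-th minimum $\zeta_j(V)$ is the infimum of the real numbers $\lambda$ such that the Zariski closure in $V$ of the set of nonzero vectors of height at most $\lambda$ has dimension at least $j$. Let $\sigma_1\le\dots\le\sigma_m$ be the levels of the elements of an adapted basis of $V$.

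\begin{cor}\label{cor:mink}
For every bundle $V$ and $1\le j\le m$,
\[
\zeta_j(V)\ge\frac{\sigma_1+\dots+\sigma_j}j+\frac12\log j-\frac{3-\gamma}2 .
\]
In particular, if $h(W)\ge0$ for all subspaces $W\subset V$, the Zariski closure of the set of vectors of height at most $\log R$ has dimension at most $e^{3-\gamma}R^2<12R^2$.
\end{cor}

\begin{proof}
Let $\lambda>\zeta_j(V)$. There is a subvariety $Z\subset\P(V)$, of dimension $d$ with $a=d+1\ge j$, in which the points of height at most $\lambda$ are dense. Its Chow form is a homogeneous polynomial of degree $D$ in the $a\times a$ minors of a generic $a\times m$ matrix. Hence
\[
w_V(Z)\ge\frac{\sigma_1+\dots+\sigma_a}a\ge\frac{\sigma_1+\dots+\sigma_j}j .
\]
By \eqref{eq:zhang} and Theorem~\ref{thm:main}, $\lambda\ge\hb_V(Z)\ge w_V(Z)+s_d-1$. Since $2s_d\ge\log a+\gamma-1$, this proves the first statement. Under the hypothesis of the second one we have $\sigma_1\ge0$, and the bound on the dimension follows.
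\end{proof}

\begin{exmpl}
Let $V$ be the trivial bundle. By the product formula and the inequality between arithmetic and geometric means, a vector with $j$ nonzero coordinates has height at least $\frac12\log j$. Equality holds when these coordinates are roots of unity. Hence $\zeta_j(V)=\frac12\log j$, and Corollary~\ref{cor:mink} is optimal up to the additive constant. Likewise, by Example~\ref{exm:coord}, the constant $c_d$ in Theorem~\ref{thm:main} cannot be replaced by a number larger than $s_d$, and we have $c_0=s_0$ and $c_1=s_1$.
\end{exmpl}

\begin{ques}
Is $\widehat h(Z)\ge s_d$ for every Chow semistable cycle of dimension $d\ge2$?
\end{ques}

\end{document}
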